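# Universality of Dyson Brownian motion for every β > 0, and the Pearcey$_\beta$ line ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider Dyson Brownian motion on the line or the circle, with any $\beta>0$ and arbitrary deterministic initial data. Suppose that the elapsed microscopic time tends to infinity, however slowly, and that the Stieltjes transform of the free convolution converges on the microscopic scale. We prove that the particle system then converges to a limit determined by $\beta$ and the limiting transform. This gives fixed-energy bulk universality, edge universality and cusp universality for every $\beta>0$. The cusp limit is a new object, the Pearcey$_\beta$ line ensemble. In particular, we prove the sine, Tracy–Widom and Pearcey statistics for unitary Brownian motion conjectured by Adhikari and Landon. We also prove a local law with Gaussian tails whose constants depend only on $\beta$.

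## 1. Introduction

Dyson [D] predicted that his Brownian motion reaches local equilibrium almost immediately. Adhikari and Landon [AL] proved a local law and rigidity, up to factors $N^\varepsilon$, for Brownian motion on $U(N)$ started at the identity. They conjectured that its local statistics are sine in the bulk, Tracy–Widom at the edges, and Pearcey at the cusp that forms at time 4.

### 1.1 Previous results

* **Bulk.** Landon, Sosoe and Yau [LSY] proved fixed-energy universality for the classical $\beta$, after time $N^{-1+\varepsilon}$, for locally regular initial data. For $\beta=2$, determinantal formulas give further results [CNV, AsL]. For rational $\beta$, Bourgade and Huang [BoH] characterized the Sine$_\beta$ and Airy$_\beta$ point processes by loop equations.
* **Edge.** The Airy$_\beta$ line ensemble was constructed in [L, GXZ, HZ]. Following [AH, AgH], Huang, Xu and Xu [HXX] proved convergence to it for all $\beta>0$, at a regular square-root edge at a macroscopic time.
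* **Cusp.** The Pearcey process ($\beta=2$) is due to [BH, TW]. For bridges on the circle see [LW]. Cusp universality for Wigner-type matrices was proved for $\beta=2$ in [EKS] and for $\beta=1$ in [CEKS]. To my knowledge, even the existence of a cusp limit was unknown for general $\beta$.
* **Local laws.** The dynamical local laws of [HL, AL] lose factors that grow with $N$. A local law with no loss is known for $\beta$-ensembles in equilibrium [BMP].

### 1.2 Results

Fix $\beta>0$. A *Dyson system* is the ordered solution of

$$dx_i=\sqrt{2/\beta}\,dB_i+\Big(v+\sum_{j\ne i}\frac1{x_i-x_j}\Big)dt \tag{1.1}$$

started at a time $t_0$ from a deterministic, weakly increasing configuration. The constant $v\in\mathbb R$ allows a moving frame. There are two cases.

* *Line* ($\ell=\infty$). There are $N$ particles with consecutive integer labels. We put $x_i=-\infty$ for smaller labels and $x_i=+\infty$ for larger ones.
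* *Circle* of length $\ell<\infty$. Here $x_{i+N}=x_i+\ell$ and $B_{i+N}=B_i$ for $i\in\mathbb Z$, and sums are principal values. This is the cotangent interaction.

Let $\mathbb H$ be the upper half-plane, and put

$$\mu_t=\sum_i\delta_{x_i(t)},\qquad G_t(z)=\sum_i\frac1{x_i(t)-z}-v.$$

The deterministic approximation $m_t(z)$ is the unique solution in $\mathbb H$ of

$$m_t(z)=G_{t_0}\big(z+(t-t_0)m_t(z)\big),\qquad z\in\mathbb H. \tag{1.2}$$

It describes free convolution with the semicircle law on the line, and with free unitary Brownian motion on the circle.

**Theorem 1 (local law).** There is $C=C(\beta)$ such that, for every Dyson system and all $t\ge t_0$, $z\in\mathbb H$ and $\lambda>0$,

$$\mathbb P\big(\operatorname{Im}z\,|G_t(z)-m_t(z)|>\lambda\big)\le Ce^{-\lambda^2/C}.$$

Consider a sequence of Dyson systems started at times $-T_n$, with $T_n,N_n,\ell_n\to\infty$ (the value $\ell_n=\infty$ is allowed). We say it has *profile* $m^*:\mathbb H\to\mathbb H$ if

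$$m^n_0(z)\to m^*(z)\qquad\text{for all }z\in\mathbb H.$$

Put $t_*=\lim_{y\to\infty}y/\operatorname{Im}m^*(\mathrm iy)\in(0,\infty]$. Let $\mathcal M$ be the space of locally finite measures on $\mathbb R$ with the vague topology. The height function is $H_t(s)=\max\{i:x_i(t)\le s\}$. Its deterministic counterpart $F_t$ is defined in Section 2.

**Theorem 2 (universality).** Suppose a sequence of Dyson systems has profile $m^*$.

(a) The process $(\mu^n_t)_{t<t_*}$ converges in law in $C((-\infty,t_*),\mathcal M)$. The limit depends only on $\beta$ and $m^*$.

(b) Suppose $m^*$ is not constant. Then the labels can be shifted deterministically so that $F^n_0$ converges in $L^1_{\rm loc}$. Take such labels, and drive all systems by one family $(B_i)_{i\in\mathbb Z}$ of two-sided Brownian motions, using $-N/2<i\le N/2$ on the circle. Then each $x^n_i$ converges in probability in $C((-\infty,t_*),[-\infty,\infty])$. The limit depends only on $\beta$, $m^*$, $\lim F_0^n$ and $(B_i)$.

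To name the limits we use two known results.

* The Gaussian $\beta$-ensemble at the centre of its spectrum, scaled to density one, converges to the Sine$_\beta$ process [VV].
* Let $\lambda_1\ge\dots\ge\lambda_N$ be the stationary solution of (1.1) on the line with $v$ replaced by $-\lambda_i/2$. Then $N^{1/6}\lambda_k(tN^{-1/3})-2N^{2/3}$ converges in law, locally uniformly in $(k,t)$, to the Airy$_\beta$ line ensemble $\mathcal A^\beta_k(t)$ [GXZ; HZ, Theorem 1.2].

**Theorem 3 (bulk, edge and cusp).** Let $T_n,N_n,\ell_n\to\infty$, and write the initial positions as $T_na_i$.

(a) The limit with profile $m^*\equiv\mathrm i\pi$ is stationary, with marginal Sine$_\beta$. This profile occurs whenever $G_{-T_n}(T_nz)\to\mathrm i\pi$ on $\mathbb H$.

For (b) and (c), choose labels with $a_0<0<a_1$, put $p_k=\sum_ia_i^{-k}$, and assume

$$T_n=p_2,\qquad v=p_1/p_2,\qquad \min_i|a_i|\to\infty. \tag{1.3}$$

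The first two conditions only select the time and place of observation.

(b) If $(p_3,p_4)\to(-1,0)$, the profile is $\sqrt z$, and $(x_{1-k}(t))_{k\ge1}$ converges in law to $(\mathcal A^\beta_k(t)-t^2/4)_{k\ge1}$.

(c) If $(p_3,p_4)\to(0,1)$, the profile is $e^{\mathrm i\pi/3}z^{1/3}$, and $(x_i)_{i\in\mathbb Z}$ converges in law to an ordered family of continuous curves $\mathcal P^\beta_i:\mathbb R\to\mathbb R$. Its law depends only on $\beta$. We call it the **Pearcey$_\beta$ line ensemble**. For $\beta=2$ it is the Pearcey process.

(d) Every nonconstant profile satisfies $\Phi(m^*(z))=-z$, where $\Phi$ is meromorphic, real on $\mathbb R$, and

$$\Phi'''(w)=6\gamma+6\sum_j(a_j^*-w)^{-4},\qquad\gamma\ge0.$$

Here $\sum\delta_{a_j^*}$ is the vague limit of $\sum\delta_{a_i}$. If $\min|a_i|\to\infty$ and $m^*$ is not affine, the limit is that of (b) or (c), up to translations of space and time, Brownian scaling, reflection and a constant drift.

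In matrix normalization, (a) applies to $V+\sqrt t\,W$ at an energy $E$ as soon as $Nt\to\infty$ and $N^{-1}\operatorname{Tr}(V-E-tz)^{-1}$ tends to a constant in $\mathbb H$ for all $z\in\mathbb H$. Parts (b) and (c) require no limiting density and no rate of convergence.

Now let $\theta_1\le\dots\le\theta_N$ start at $0$ and solve

$$d\theta_i=\sqrt{\tfrac2{\beta N}}\,dW_i+\frac1{2N}\sum_{j\ne i}\cot\frac{\theta_i-\theta_j}2\,d\tau.$$

Extend the labels by $\theta_{i+N}=\theta_i+2\pi$. For $\beta=2$ these are the eigenangles of unitary Brownian motion. Let $\varrho_\tau$ be the limiting density. For $\tau\le4$ its right edge is $\Theta_\tau=\frac12\sqrt{\tau(4-\tau)}+2\arcsin(\sqrt\tau/2)$.

**Theorem 4 (unitary Brownian motion).** For every $\beta>0$ the following limits hold in law.

(a) If $\tau>0$ and $\varrho_\tau(E)>0$, then $\{N\varrho_\tau(E)(\theta_i(\tau)-E)\}_i$ converges to Sine$_\beta$.

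(b) If $\tau=\tau_N\in(0,4)$ and $\sqrt N(4-\tau)\to\infty$, then

$$\Big(\frac{2^{1/3}N^{2/3}}{\tau^{1/2}(4-\tau)^{1/6}}\big(\theta_{N+1-k}(\tau)-\Theta_\tau\big)\Big)_{k\ge1}\to\big(\mathcal A_k^\beta(0)\big)_{k\ge1}.$$

(c) Locally uniformly in $(i,t)\in\mathbb Z\times\mathbb R$,

$$\tfrac12(3N^3)^{1/4}\Big(\theta_{N+i}\big(4+4t/\sqrt{3N}\big)-\pi\Big)\to\mathcal P^\beta_i(t).$$

Theorem 1 gives Gaussian tails for particle counts, so all correlation measures also converge vaguely. Unlike some of the works above, we give no rates and do not treat general external potentials.

### 1.3 Method

We use the method of characteristics, as in [HL, AL], and the synchronous coupling of [BEYY]. Following a coupling along characteristics is an idea of Bourgade [Bo].

The main new ingredient is a differential inequality for the $L^1$ distance between two height functions, weighted by a moving Poisson kernel. It needs no level repulsion, so it survives the collisions that occur for $\beta<1$. For a nonconstant profile, this distance is already small in the distant past. In the bulk, we run the systems independently until their mean heights differ by an integer, and then couple them. A dissipation term in the inequality drives the distance to zero.

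## 2. Preliminaries

By [CL1, CL2], for every $\beta>0$ and all ordered initial data, (1.1) has a unique ordered strong solution, and $|x_i-x_j|^{-1}$ is locally integrable in time for $i\ne j$. In particular, the particles are distinct at almost every time.

The following facts about (1.2) are standard [B1, B2]. We have $m_t(z)=\int(r-z)^{-1}\nu_t(dr)-v$, where $\nu_t$ has compact support and mass $N$ on the line, and is periodic with mass $N$ per period on the circle. Uniqueness in (1.2) gives

$$m_{t'}\big(z-(t'-t)m_t(z)\big)=m_t(z) \tag{2.1}$$

whenever $t'\ge t_0$ and the argument lies in $\mathbb H$. Hence $\partial_tm=mm'$.

Write $z=E+\mathrm i\eta$. Every holomorphic $f:\mathbb H\to\mathbb H$ satisfies

$$|f'(z)|\le\operatorname{Im}f(z)/\eta,\qquad |f(z)|\le C|f(\mathrm i)|(1+|z|^2)/\eta. \tag{2.2}$$

We write $\|\cdot\|_2$ for the norm of $L^2(\mathbb P)$, and set

$$c=\frac1\beta-\frac12,\qquad \Delta_t=G_t-m_t,\qquad P_z(s)=\frac{\eta}{|s-z|^2}.$$

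Let $F_t$ be the distribution function of $\nu_t$, normalized as follows: $F_{t_0}=H_{t_0}$, and $F_t(-\infty)$ (line) or $\int_0^\ell F_t+Nvt$ (circle) is constant in time. Then

$$\int(F_t-F_{t'})P_z=\tfrac12\int_{t'}^t\operatorname{Im}\big(m_r(z)^2\big)\,dr, \tag{2.3}$$

because the two sides have the same gradient in $z$ and the same limit at $\mathrm i\infty$.

Put $h_t=H_t-F_t$ and $g_t(z)=\int h_tP_z$. Then $g_t$ is the imaginary part of a primitive of $\Delta_t$. When we shift labels, we shift $H$ and $F$ by the same integer, so $h$ and $g$ do not change.

Apply Itô's formula to $-\sum\log(x_i-z)$ on the line, or to $-\sum_{i=1}^N\log\sin(\pi(x_i-z)/\ell)$ on the circle. After symmetrizing the interaction, the drift is $\frac12G^2+cG'$ plus a real constant. Differentiating in $z$ gives

$$dG_t(z)=-\sqrt{2/\beta}\sum_i\frac{dB_i}{(x_i-z)^2}+(GG'+cG'')\,dt. \tag{2.4}$$

Taking imaginary parts along a path with $\dot z_t=-w$ gives

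$$d\,g_t(z_t)=-\sqrt{2/\beta}\sum_iP_{z_t}(x_i)\,dB_i+\operatorname{Im}\big[(m-w)\Delta+\tfrac12\Delta^2+cG'\big]dt. \tag{2.5}$$

Define

$$Q_t(z)=\int P_z^2\,d\mu_t,\qquad A_t(z)=\frac{\operatorname{Im}G_t(z)}\eta-G_t'(z),$$

and define $\tilde Q,\tilde A$ in the same way from $\nu_t,m_t$. With $d_i=x_i-z$ we have $A=\sum-2\mathrm i\eta/(d_i^2\bar d_i)$ and $\eta G''-\mathrm iA=\sum4\mathrm i\eta^2/(d_i^3\bar d_i)$. Therefore

$$\operatorname{Re}A=2Q,\qquad|\eta G''-\mathrm iA|\le4Q. \tag{2.6}$$

Likewise $\operatorname{Re}\tilde A=2\tilde Q$, and $\tilde Q\le\operatorname{Im}m/\eta$.

The martingale in (2.4) has bracket rate at most $CQ/\eta^2$. The martingale in (2.5) has bracket rate between $(2/\beta)Q$ and $C(1+\eta/\ell)^2Q$. These bounds are immediate on the line. On the circle, choose representatives with $|x_i-E|\le\ell/2$ and use

$$\Big|\sum_k(d_i+k\ell)^{-2}\Big|=\frac{(\pi/\ell)^2}{|\sin(\pi d_i/\ell)|^2}\le\frac{\pi^2}{4|d_i|^2},\qquad\sum_kP_z(x_i+k\ell)\le C(1+\eta/\ell)P_z(x_i).$$

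## 3. Proof of Theorem 1

Let $\Lambda=\sup_{t,z}\mathbb E\,\eta|\Delta_t(z)|$. This is finite, since $\Delta_t(z)=\int h_t(s)(s-z)^{-2}ds$ and $h_t$ has oscillation at most $2N$. By Cauchy's estimate, $\mathbb E|Q-\tilde Q|\le C\Lambda\eta^{-2}$.

**Step 1: the equation along a characteristic.** Fix $t_1$ and $z$. For $t_0\le t\le t_1$ put

$$w=m_{t_1}(z),\quad z_t=z+(t_1-t)w,\quad\eta_t=\operatorname{Im}z_t,\quad r_t=\eta_t/\eta,\quad q=\eta\operatorname{Im}w.$$

Then $\eta_t^{-2}dt=q^{-1}d(1/r_t)$. All functions below are evaluated at $(t,z_t)$.

Let $D=\eta_t(G-w)$, so that $D_{t_0}=0$. From (2.4) and $\operatorname{Im}w=\operatorname{Im}G-\operatorname{Im}D/\eta_t$ we get

$$dD=dM+\big[-AD+c\eta_tG''+\eta_t^{-2}D\operatorname{Im}D\big]dt.$$

Here $d\langle M,\bar M\rangle\le\epsilon^{-1}Q\,dt$ for some $\epsilon=\epsilon(\beta)>0$. By (2.6), the shifted variable $Y=D-\mathrm ic$ satisfies

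$$dY=dM+\big[-AY+\mathcal E+\eta_t^{-2}D\operatorname{Im}D\big]dt,\qquad|\mathcal E|\le4|c|Q.$$

Thus the damping $\operatorname{Re}A$, the noise and the error $\mathcal E$ are all governed by the same rate $Q$.

**Step 2: a supermartingale.** Let $V=e^{\epsilon|Y|^2}$ and $b=2\epsilon|Y||D|^2/\eta_t^2$. The drift of $V$ is at most

$$\epsilon VQ\big(-2|Y|^2+8|c||Y|+\epsilon^{-1}\big)+bV\le Q(C_1-2V)+bV,$$

with $C_1=C_1(\beta)$. Put

$$\Gamma_t=\int_{t_0}^tQ-\int_{t_0}^{t_1}\tilde Q,\qquad\omega(s)=(1+|s|)^{-2}.$$

Since $|\omega'|\le2\omega$, the process

$$U_t=V_t\,\omega(\Gamma_t)\,e^{-\int_{t_0}^tb}+C_1\int_{\Gamma_t}^\infty\omega$$

is a nonnegative local supermartingale with $U_{t_0}\le C$. Hence $\mathbb P(\sup U\ge K)\le C/K$.

Since $\tilde Q\le\operatorname{Im}w/\eta_t$, we also have $|\Gamma_t|\le\Xi+\log r_t$, where $\Xi=\int_{t_0}^{t_1}|Q-\tilde Q|$ satisfies $\mathbb E\,\Xi\le C\Lambda/q$.

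**Step 3: the case $q\ge128\lambda$.** Let $\lambda\ge\max(1,2|c|,\epsilon^{-1/2})$. Let $\sigma$ be the first time that $|D_t|=\lambda r_t^{1/4}$. If $\sigma\le t_1$, then

$$\int_{t_0}^\sigma b\le\frac{4\epsilon\lambda^3}q\int_0^1s^{-3/4}ds\le\frac{\epsilon\lambda^2}8,\qquad|Y_\sigma|\ge\frac\lambda2r_\sigma^{1/4}.$$

If also $\Xi\le e^{\epsilon\lambda^2/32}$, it follows that

$$U_\sigma\ge\frac{\exp(\epsilon\lambda^2\sqrt{r_\sigma}/8)}{(1+\Xi)^2(1+\log r_\sigma)^2}\ge C^{-1}e^{\epsilon\lambda^2/16}.$$

Therefore

$$\mathbb P\big(\eta|\Delta_{t_1}(z)|>\lambda\big)\le C(1+\Lambda)e^{-\epsilon\lambda^2/32}. \tag{3.1}$$

**Step 4: the case $q<128\lambda$.** The functions $y\operatorname{Im}m(E+\mathrm iy)$ and $y\operatorname{Im}G(E+\mathrm iy)$ are nondecreasing in $y$. They tend to $N$ on the line and to $\infty$ on the circle. On the line with $N\le128\lambda$ we have trivially $\eta|\Delta|\le256\lambda$.

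Otherwise choose $y_*>\eta$ with $y_*\operatorname{Im}m(E+\mathrm iy_*)=128\lambda$, and apply (3.1) at that point. Outside the exceptional event, (2.2) and monotonicity give $|\Delta'(E+\mathrm iy)|\le257\lambda/y^2$ for $y\le y_*$. Integrating, $\eta|\Delta(z)|\le258\lambda$.

So (3.1), with $258\lambda$ on the left, holds for all $z$. Integrating this tail bound gives $\Lambda\le C\sqrt{\log(2+\Lambda)}$. Hence $\Lambda\le C$, and the theorem follows. ∎

By Cauchy's estimate we obtain

$$\|\Delta^2\|_2+\|\Delta'\|_2+\|A-\tilde A\|_2\le C\eta^{-2}. \tag{3.2}$$

Also, $\|g(z)-g(z')\|_2$ is at most $C$ times the hyperbolic distance between $z$ and $z'$.

## 4. Height functions

Fix a smooth probability density $\rho$ supported in $[-1,1]$, and put $\rho_{s,\delta}=\delta^{-1}\rho((\cdot-s)/\delta)$.

**Lemma 5.** Fix $t$ and $z$. Put $\mathring h=h_t-g_t(z)/\pi$ and $J=\eta^2\tilde Q_t(z)$. For $R\ge2$,

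$$\Big\|\int_{|s-E|\le R\eta}|\mathring h|\Big\|_2\le CR\eta\log(R+J).$$

Consequently, by dyadic summation,

$$\Big\|\int_{|s-E|>R\eta}|\mathring h|P_z\Big\|_2\le\frac{C\log(R+J)}R,\qquad\Big\|\int|\mathring h|P_z\Big\|_2\le C\log(2+J).$$

*Proof.* Let $f\in C^2$ be supported in an interval of length $\delta$. It has an almost analytic extension $\tilde f$, supported on a set of area $O(\delta^2)$, with $|\bar\partial\tilde f(z')|\le C|\operatorname{Im}z'|\sup|f''|$. The Helffer–Sjöstrand formula and Theorem 1 give $\|\int f\,d(\mu-\nu)\|_2\le C\delta^2\sup|f''|$.

Write $h(s;\delta)=\int h_t\rho_{s,\delta}$. Taking $f'=\rho_{s,\delta}-\rho_{s',\delta'}$, we get

$$\|h(s;\delta)-h(s';\delta')\|_2\le C\qquad\text{if }|s-s'|\le2\delta,\ \delta\le\delta'\le2\delta.$$

Chaining through the scale $R\eta$ gives $\|h(s;\delta)-h(E;\eta)\|_2\le C\log(R\eta/\delta)$ for $\delta\le\eta$ and $|s-E|\le2R\eta$.

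Since $H$ is monotone,

$$h(s-\delta;\delta)-\nu([s-2\delta,s])\le h_t(s)\le h(s+\delta;\delta)+\nu([s,s+2\delta]).$$

The integral of the $\nu$ terms over $|s-E|\le R\eta$ is at most $C\delta\,\nu([E-3R\eta,E+3R\eta])\le C\delta R^4J$. Choose $\delta=\eta R^{-3}(1+J)^{-1}$. This proves the first bound with $h_t-h(E;\eta)$ in place of $\mathring h$. Dyadic summation of that bound gives $\|g_t(z)/\pi-h(E;\eta)\|_2\le C\log(2+J)$, which completes the proof. ∎

**Lemma 6.** Let $1\le R<\ell/8$ and let $I$ be a time interval. Then

$$\mathbb E\sup_{t,t'\in I}\Big|\int(H_t-H_{t'})\rho_{\pm2R,R}\Big|\le C(1+|I|)\sup_{t\in I}\big(1+|m_t(\mathrm iR)|\big)^2.$$

*Proof.* With $f=\rho_{\pm2R,R}$ we have $d\int H_tf=-\sum f(x_i)dx_i-\beta^{-1}\sum f'(x_i)dt$. Write $G=G_t(\mathrm iR)$.

There are at most $CR|G|$ particles in $[-4R,4R]$. After symmetrization, each pair of them contributes $O(R^{-2})$ to the drift. At a point of $[-3R,3R]$, the force from the remaining particles together with $v$ is $O(|G|)$, by comparison with the sum defining $G$. So the drift and the bracket rate are at most $C(1+|G|)^2$. Apply Theorem 1 and Doob's inequality. ∎

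**Lemma 7.** Suppose a sequence has profile $m^*$, and put $\kappa_n=\int F^n_0\rho$. Then $m^n_t(z)$ converges locally uniformly on $(-\infty,t_*)\times\mathbb H$ to a limit $m_t^*(z)\in\mathbb H$. Also, $F^n_t-\kappa_n$ converges in $L^1_{\rm loc}$, locally uniformly in $t$. Both limits depend only on $m^*$.

*Proof.* Let $t_n\to t<t_*$. The function $z-tm^*(z)$ has imaginary part tending to $\infty$ along the imaginary axis. By (2.1), $m^n_{t_n}(z-t_nm^n_0(z))=m_0^n(z)$ near $\mathrm iy$, for a fixed large $y$ and all large $n$. By (2.2), the $m^n_{t_n}$ form a normal family. Every limit satisfies $m^*_t(z-tm^*(z))=m^*(z)$ on an open set, and this determines it.

In particular $\nu^n_0$ converges vaguely, so $F^n_0-\kappa_n$ converges. By (2.3), $2\pi(F^n_{t_n}-F^n_0)$ is the imaginary part of the boundary value of $\int_0^{t_n}(m^n_r)^2dr$. These holomorphic functions converge and are $O(\eta^{-2})$ on bounded sets, so their boundary values converge as distributions. Monotone functions that converge as distributions converge in $L^1_{\rm loc}$. ∎

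For $|s|\le R$, the value $H_t(s)$ lies between the two integrals $\int H_t\rho_{\pm2R,R}$, and these differ by at most $\mu_t([-3R,3R])$. Lemmas 6 and 7 and Theorem 1 therefore give:

$$\text{the oscillation of }H^n_t(s)\text{ on each compact subset of }(-\infty,t_*)\times\mathbb R\text{ is tight.} \tag{4.1}$$

## 5. The contraction inequality

Let $x=x^n$ and $y=y^n$ be two sequences with the same profile $m^*$, driven by Brownian motions in a common filtration. Superscripts $x,y$ indicate the system. Fix $z_0\in\mathbb H$, and for $t\le0$ put

$$w=m^*(z_0),\quad z_t=z_0-tw,\quad\eta_t=\operatorname{Im}z_t,\quad P_t=P_{z_t}.$$

Constants may now depend on $m^*$ and $z_0$. We have $\eta_t\asymp1+|t|$. By Lemma 7, for both systems $m_t^n(z_t)\to w$, and $\tilde Q_t(z_t)$ tends to a common limit $Q_t^*$.

Define

$$u_t=H^x_t-H^y_t,\qquad\zeta_t=\kappa^x-\kappa^y+\frac{g^x_t(z_t)-g^y_t(z_t)}\pi,\qquad\mathring h_t=h_t-\frac{g_t(z_t)}\pi.$$

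By Lemma 7,

$$u_t=\zeta_t+\mathring h^x_t-\mathring h^y_t+o(1), \tag{5.1}$$

where the error is deterministic and tends to $0$ in $L^1_{\rm loc}$, locally uniformly in $t$.

Fix a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and put

$$\psi_t=\chi(\cdot/L)P_t,\qquad\varphi_t=P_t-\psi_t,\qquad\Psi_t=\int|u_t|\psi_t.$$

Let $K_n=\lfloor\min(N^x,N^y)/3\rfloor$. We call the systems *synchronized* when $x_i$ and $y_i$ have the same Brownian increments for all $|i|\le K_n$ for which both are finite.

**Proposition 8.** Fix $S\ge1$. Suppose that the labels are determined by time $-S$ and the systems are synchronized on $[-S,0]$. Suppose that $H^x_{-S}(0)$ is tight and $\zeta_{-S}$ is bounded in $L^2$. Then, for each large $L$,

$$d\Psi_t\le dM_t+\Big[\alpha_t\Psi_t-\tfrac12Q^*_t\big(\Psi_t-\pi|\zeta_t|\big)_++e_t\Big]dt \tag{5.2}$$

on $[-S,0]$, up to a stopping time that exceeds $0$ with probability $1-o(1)$. Here $M$ is a continuous local martingale, $\alpha,e\ge0$, and

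$$\limsup_n\mathbb E\int_{-S}^0\alpha_t\,dt\le C,\qquad\limsup_n\mathbb E\int_{-S}^0e_t\,dt\le C_S\frac{\log L}L.$$

The constant $C$ does not depend on $S$ or $L$.

*Proof.* By (2.5) and (3.2), $\zeta_t$ is bounded in $L^2$ on $[-S,0]$. By (5.1) and Lemma 5,

$$W_t:=\int_{-8L}^{8L}|u_t|\quad\text{satisfies}\quad\|W_t\|_2\le C_SL\log L+o(1). \tag{5.3}$$

Together with (4.1), this shows that the suprema of $|H^x|$ and $|H^y|$ on compact sets are tight. So, with probability $1-o(1)$, only particles with labels $|i|\le K_n$ visit $[-2L,2L]$. We stop when this fails.

**Step 1: Itô's formula.** Let $X_i=x_i\vee y_i$ and $Y_i=x_i\wedge y_i$. Since both configurations are ordered,

$$|u|=\sum_i1_{[Y_i,X_i)},\qquad u_+=\sum_{i:\,x_i<y_i}1_{[x_i,y_i)},\qquad\Psi=\sum_i\int_{Y_i}^{X_i}\psi.$$

Let $b_i^x,b_i^y$ be the drifts in (1.1). For a synchronized pair, $x_i-y_i$ is absolutely continuous, so no local time appears. The drifts $(b_i^X,b_i^Y)$ of $(X_i,Y_i)$ are $(b^x_i,b^y_i)$ if $x_i>y_i$, and $(b_i^y,b_i^x)$ otherwise. The drift of $\Psi$ is therefore

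$$\int|u|\big(\partial_t\psi+\beta^{-1}\psi''\big)+\sum_i\big[\psi(X_i)b_i^X-\psi(Y_i)b^Y_i\big], \tag{5.4}$$

where infinite positions contribute nothing to the sum. We bound this at a time when neither system has a collision.

**Step 2: monotonicity.** Let a hat denote projection onto $[-8L,8L]$. Let $I$ be a finite interval of labels outside which $\hat x_i=\hat y_i=\pm8L$. Put

$$\mathcal R^x(z)=G^x(z)-\sum_{j\in I}\frac1{\hat x_j-z}.$$

This is holomorphic for $|z|<8L$, and for $|x_i|\le2L$,

$$b_i^x=\sum_{j\in I\setminus\{i\}}\frac1{x_i-\hat x_j}-\mathcal R^x(x_i).$$

Define $\mathcal R^y$ likewise. Let $\mathcal R,\mathsf G,\boldsymbol\mu$ be the averages of $\mathcal R^x,G^x,\mu^x$ with their $y$ counterparts. Let $\delta=\sup_{[-2L,2L]}|\mathcal R^x-\mathcal R^y|$.

The function $r\mapsto1/(s-r)$ increases on each side of $s$. So, when $X_i$, respectively $Y_i$, lies in $[-2L,2L]$,

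$$\begin{aligned}b_i^X&\le\sum_{j\in I\setminus\{i\}}\frac1{X_i-\hat X_j}-\mathcal R(X_i)+\delta,\\ b_i^Y&\ge\sum_{j\in I\setminus\{i\}}\frac1{Y_i-\hat Y_j}-\mathcal R(Y_i)-\delta.\end{aligned} \tag{5.5}$$

We keep part of the slack in these inequalities. Put $\Psi^\pm=\int u_\pm\psi$. If $x_i>y_i$, the slack in the first one is at least

$$\int_{-8L}^{8L}\frac{u_+(r)}{(x_i-r)^2}\,dr\ge P_t(x_i)\Psi^+.$$

Here we used $(s-r)^{-2}\ge P_z(s)P_z(r)$, which follows from $\eta|s-r|\le|s-z||r-z|$. If $x_i\le y_i$, the slack in the second inequality is likewise at least $P_t(x_i)\Psi^-$. The total gain in (5.4) is thus at least

$$Q^L\min(\Psi^+,\Psi^-),\qquad Q^L:=\sum_i\psi(x_i)P_t(x_i).$$

**Step 3: symmetrization.** Let $k(s,r)=(\psi(s)-\psi(r))/(s-r)$, with $k(s,s)=\psi'(s)$. With all indices in $I$, and omitting terms with $\psi(X_i)=0$ on the left,

$$\sum_{i\ne j}\frac{\psi(X_i)}{X_i-\hat X_j}=\frac12\sum_{i,j}k(\hat X_i,\hat X_j)-\frac12\sum_i\psi'(X_i).$$

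The same holds for $Y$. Since $k$ is symmetric and $\{X_j,Y_j\}=\{x_j,y_j\}$,

$$\frac12\sum_{i,j}\big[k(\hat X_i,\hat X_j)-k(\hat Y_i,\hat Y_j)\big]=\sum_i\big[\phi(\hat X_i)-\phi(\hat Y_i)\big],$$

where $\phi(s)=\frac12\sum_j[k(s,\hat x_j)+k(s,\hat y_j)]$.

Define

$$\mathcal Tf(s)=\int\Big[\frac{f(s)-f(r)}{s-r}+\frac{rf(s)}{1+r^2}\Big]\boldsymbol\mu(dr)-f(s)\operatorname{Re}\mathsf G(\mathrm i),\qquad\mathcal Df=\partial_tf+(\mathcal Tf)'+cf''.$$

Since $k(s,r)=\psi(s)/(s-r)$ for $|r|\ge8L$, the definition of $\mathcal R$ gives $\phi-\psi\mathcal R=\mathcal T\psi$. Hence (5.4) is at most

$$\int_{-8L}^{8L}|u|\,\mathcal D\psi-Q^L\min(\Psi^+,\Psi^-)+2\delta\operatorname{Im}\mathsf G(z_t). \tag{5.6}$$

**Step 4: the first term of (5.6).** The operator $\mathcal T$ maps $(s-z)^{-1}$ to $-\mathsf G(z)(s-z)^{-1}$. Therefore

$$\mathcal DP_t=\operatorname{Im}\Big[\frac{\mathsf G(z_t)-w}{(s-z_t)^2}+\frac{2c}{(s-z_t)^3}\Big]\le\alpha^0P_t,\qquad\alpha^0:=\frac{|\mathsf G(z_t)-w|}{\eta_t}+\frac{2|c|}{\eta_t^2}.$$

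The remainder $\varphi$ satisfies $|\partial_s^j\varphi|\le C_S(L+|s|)^{-2-j}$ for $j\le2$, and $|\partial_t\varphi|\le C_SL^{-2}$.

For $|s|\le8L$, the $s$-derivative of the integrand in $\mathcal T\varphi$ is at most $C_SL^{-2}(1+r^2)^{-1}$ in absolute value. For $|r|\le16L$ this follows from the bounds on $\varphi'$ and $\varphi''$. For $|r|>16L$ it follows by writing the integrand as

$$\frac{\varphi(s)(1+rs)}{(s-r)(1+r^2)}-\frac{\varphi(r)}{s-r}.$$

Put $Z=1+|G^x(\mathrm i)|+|G^y(\mathrm i)|$, so that $\|Z\|_2\le C_S$. Since $\int(1+r^2)^{-1}d\boldsymbol\mu\le Z$ and $\alpha^0\le C_SZ$, we get $\mathcal D\psi\le\alpha^0\psi+C_SZL^{-2}$ on $[-8L,8L]$. The first term of (5.6) is thus at most $\alpha^0\Psi+C_SZW/L^2$. By (5.3), the last summand can be included in $e$.

**Step 5: the last term.** We have

$$\mathcal R^x-\mathcal R^y=G^x-G^y-\int_{-8L}^{8L}\frac{u(s)}{(s-z)^2}\,ds.$$

Apply Cauchy's formula to $(z^2-16L^2)^2(\mathcal R^x-\mathcal R^y)$ on the circle $|z|=4L$, where $|z^2-16L^2|=8L|\operatorname{Im}z|$. This gives

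$$\delta\le CL^{-3}\oint\big(|\operatorname{Im}z|^2|G^x-G^y|+W\big)|dz|.$$

By Theorem 1, Lemma 7 and (5.3), $\|\delta\|_2\le C_SL^{-1}\log L+o(1)$. So the last term of (5.6) can be included in $e$.

**Step 6: the dissipation.** Put $\alpha=\alpha^0+|Q^x_t(z_t)-Q_t^*|$. By (3.2), $\mathbb E\alpha_t\le C\eta_t^{-2}+o(1)$, which gives the claimed bound on $\alpha$.

We have $|Q^x_t(z_t)-Q^L|\le C_SZL^{-2}$ and $\Psi\le CW$. So we may replace $Q^L$ by $Q^*_t$ in (5.6), at the cost of replacing $\alpha^0$ by $\alpha$ and enlarging $e$.

Finally, $2\min(\Psi^+,\Psi^-)=\Psi-|\int u\psi|$. Since $\int\mathring h_tP_t=0$, (5.1) gives

$$\Big|\int u\psi\Big|\le\pi|\zeta|+\int\big(|\mathring h^x|+|\mathring h^y|\big)\varphi+o(1).$$

By Lemma 5, the integral on the right has $L^2$ norm at most $C_SL^{-1}\log L$. This proves (5.2). ∎

## 6. Proof of Theorem 2

We use a large parameter $T$. Call a random quantity *small* if it tends to $0$ in probability as $n\to\infty$, then $L\to\infty$, then $T\to\infty$. We need the following form of Gronwall's inequality.

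**(G)** Suppose $f\ge0$ is continuous and $df\le dM+(\alpha f+e)dt$, with $\alpha,e\ge0$ and $\limsup_n\mathbb E\int\alpha\le C$. If the initial value of $f$ and $\int e$ are small, then $\sup f$ is small.

Indeed, until $\int e$ reaches a level $\varepsilon$, the process $f\exp(-\int\alpha)+\varepsilon-\int e$ is a nonnegative local supermartingale. The maximal inequality gives (G).

Given two sequences with the same profile, we will couple and label them so that

$$\Psi_{-T}\text{ is small}, \tag{6.1}$$

and so that Proposition 8 applies on $[-T,0]$. Dropping the dissipation in (5.2) and using (G), we then obtain, for every $R$,

$$\sup_{-R\le t\le0}\int_{-R}^R|H^x_t-H^y_t|\quad\text{is small.} \tag{6.2}$$

### 6.1 Nonconstant profiles

Choose $z_0$ with $(m^*)'(z_0)\ne0$.

**Lemma 9.** For each of the two sequences, $\limsup_n\|g_{-T}(z_{-T})\|_2\le CT^{-1/2}$ for large $T$, and $\int|h_{-T}|P_{-T}$ is small.

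*Proof.* Take any $z$ with $(m^*)'(z)\ne0$. Constants in this proof may depend on $z$. Follow the exact characteristic $z^n_t=z-tm^n_0(z)$. From (2.1) and its derivative, for $t\le0$,

$$(m^n_t)'(z_t^n)=\frac1{|t|+1/(m_0^n)'(z)},\qquad\frac{\operatorname{Im}m^n_t(z^n_t)}{\operatorname{Im}z^n_t}=\frac1{|t|+\operatorname{Im}z/\operatorname{Im}m^n_0(z)}.$$

Subtract these identities and use (3.2). There is $T_0$ such that, for all large $n$,

$$|\tilde A_t(z^n_t)|+\|A_t(z_t^n)\|_2\le Ct^{-2},\qquad-T_n\le t\le-T_0. \tag{6.3}$$

In particular $\eta^2\tilde Q\le C$ along this path. This forces $\eta\le\ell_n$ there for large $n$, since otherwise $\eta^2\tilde Q\ge N_n/4$.

In (2.5) the term $(m-w)\Delta$ vanishes along the exact characteristic. Also $\operatorname{Im}G'=-\operatorname{Im}A$ and $Q\le|A|$. So the drift and the bracket rate are $O(t^{-2})$ in $L^2$. Since $g_{-T_n}=0$,

$$\|g_{-T}(z^n_{-T})\|_2\le CT^{-1/2},\qquad T_0\le T\le T_n. \tag{6.4}$$

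For $z=z_0$ we have $z^n_{-T}\to z_{-T}$, which gives the first claim.

Now let $n,T\to\infty$ along any sequence with $T\le T_n$, and put $f(s)=h_{-T}(Ts)$. Note that $z^n_{-T}/T\to m^*(z)$. By Lemma 5 and (6.4),

$$\mathbb E\int_{-R}^R|f|\le CR\log R\qquad(R\ge2).$$

The total variation of $f$ on $[-R,R]$ is at most $CR^4T^2(Q+\tilde Q)$, evaluated at $(-T,z^n_{-T})$. Its mean is bounded by (6.3). By Helly's theorem, $f$ is tight in $L^1((1+s^2)^{-1}ds)$.

By (6.4), the Poisson integral of any limit of $f$ vanishes almost surely at $m^*(z)$, for each $z$ as above. These points fill an open set. So the Poisson integral vanishes identically, and the limit is $0$. This gives the second claim. ∎

Choose deterministic labels with $\kappa^x$ bounded and $|\kappa^x-\kappa^y|\le1/2$. Drive both systems by the same Brownian family. By Lemmas 5 and 9 and (4.1), Proposition 8 applies with $S=T$.

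Since $u$ is integer valued, both $|\kappa^x-\kappa^y|$ and $|u|/2$ are at most

$$|u-(\kappa^x-\kappa^y)|\le|h^x|+|h^y|+o(1).$$

Lemma 9 now gives (6.1), and also

$$\kappa^x_n-\kappa^y_n\to0. \tag{6.5}$$

This coupling does not depend on $T$ or $L$. So the quantity in (6.2) tends to $0$ in probability as $n\to\infty$.

### 6.2 Constant profiles

Let $m^*\equiv w$ and $z_0=\mathrm i$. Then $m^*_t\equiv w$ and $Q_t^*=\operatorname{Im}w/(2\eta_t)$. By (2.5) and (3.2), the drift of $\zeta_t$ has $L^2$ norm at most $C\eta_t^{-2}+o(1)$. So the integral of its absolute value over $[-T^3,-T]$ is small.

**The coupling.** At time $-T^3$, relabel $x$ so that $H^x_{-T^3}(0)=0$. Run the systems independently until

$$\sigma=\inf\{t\ge-T^3:\zeta_t\in\mathbb Z\}\wedge(-T^2).$$

At time $\sigma$, shift the labels of $y$ so that $|\zeta_\sigma|\le1/2$. From then on, synchronize $y$ with $x$, keeping its other Brownian motions independent. By Lévy's characterization, $y$ has the correct law.

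By (2.5), $\zeta_{-T^2}$ is bounded in $L^2$ for fixed $T$. With (4.1), this shows that Proposition 8 applies with $S=T^2$. As in its proof, with probability $1-o(1)$ only labels $|i|\le K_n$ visit $[-2L,2L]$ during $[\sigma,0]$. We stop when this fails.

**Step 1: $\mathbb P(\zeta_\sigma\ne0)\to0$ as $n\to\infty$ and then $T\to\infty$.** Let $M$ be the martingale part of $\pi\zeta$, started at time $-T^3$. Before $\sigma$, independence gives $d\langle M\rangle\ge(2/\beta)Q^x_t(z_t)dt$. By (3.2),

$$\int_{-T^3}^{-T^2}Q_t^x(z_t)\,dt=\tfrac12\log T+O(1)\quad\text{in }L^1(\mathbb P)$$

for large $n$. If $\zeta$ avoids $\mathbb Z$ and the accumulated drift of $\pi\zeta$ is at most $1$, then $|M|<\pi+1$ throughout. But the expected bracket of $M$ up to its exit from $(-\pi-1,\pi+1)$ is at most $(\pi+1)^2$. Markov's inequality gives the claim.

**Step 2: $\sup_{[\sigma,-T]}|\zeta|$ is small.** Split $P_t=\psi+\varphi$ in (2.5). After $\sigma$, the bracket rate of $\zeta$ is at most

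$$C\sum_i\big(\psi(x_i)-\psi(y_i)\big)^2+C_TZL^{-2}.$$

The last term comes from $\sum_i(\varphi(x_i)+\varphi(y_i))\le C_TZ$ and the bound $C_TL^{-2}$ on $\varphi$ and on its periodization.

For large $L$ we have $|\psi'|\le C\eta_t^{-1}P_t1_{[-2L,2L]}$. Hence

$$\sum_i\big(\psi(x_i)-\psi(y_i)\big)^2\le\Big(\int|u||\psi'|\Big)^2\le C\eta_t^{-2}\Big(\int_{-2L}^{2L}|u|P_t\Big)^2.$$

On $[-T^3,0]$ we have $\eta_t^2\tilde Q\le CT^3$. So (5.1) and Lemma 5 give

$$\int_{-2L}^{2L}|u_t|P_t\le\pi|\zeta_t|+\xi_t,\qquad\|\xi_t\|_2\le C\log T+o(1). \tag{6.6}$$

Stop when $|\zeta|$ reaches $1$. The expected bracket accumulated on $[\sigma,-T]$ is then at most $CT^{-1}\log^2T+C_TL^{-2}+o(1)$. The claim follows from Doob's inequality, the drift bound and Step 1.

**Step 3: $\Psi_{-T}$ is small.** On $[-T^2,-T]$ put $\omega_t=(\eta_{-T}/\eta_t)^{1/4}\le1$. Then $\dot\omega=\frac12Q^*\omega$, and (5.2) gives

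$$d(\omega\Psi)\le\omega\,dM+\big[\alpha\,\omega\Psi+\pi\dot\omega|\zeta|+e\big]dt.$$

The initial value is small, by (6.6), Step 2 and $\omega_{-T^2}\le CT^{-1/4}$. Also $\int\dot\omega|\zeta|\le\sup|\zeta|$ is small. So (G) gives (6.1).

### 6.3 Conclusion

For $f\in C_c^1$ we have $|\int f\,d(\mu^x-\mu^y)|\le\int|f'||u|$. The space $\mathcal M$ is completely metrized by countably many such test functions. So (6.2) shows that, for any two sequences with the same profile, the Prokhorov distance between their laws on $C((-\infty,0],\mathcal M)$ tends to $0$.

Applied to two subsequences of one sequence, this shows that the laws are Cauchy and so converge. Applied to two different sequences, it shows that the limit depends only on $\beta$ and $m^*$. By Lemma 7 we may move the time origin to any $t<t_*$. This proves (a).

For (b), apply (6.5) to two subsequences. It shows that $\kappa_n$ converges modulo $1$. So the labels can be chosen to make $\kappa_n$, and hence $F^n_0$, converge.

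For two sequences with the same profile and the same $\lim F_0^n$, the coupling of Section 6.1 is the one in the statement. If hats denote projection onto $[-R,R]$, then $\sum_i|\hat x_i-\hat y_i|=\int_{-R}^R|u|$. So each $x_i^n$ is Cauchy in probability, and the limit does not depend on the sequence. Again we may move the time origin, since $m^*_t$ is nonconstant whenever $m^*$ is. ∎

## 7. Proofs of Theorems 3 and 4

**Theorem 3(a).** Stationarity follows from Theorem 2 and $m_t^*\equiv\mathrm i\pi$.

Start $N$ particles at $0$ on the line, with $v=0$ and $T_n=N/\pi^2$. At time $0$ they form a Gaussian $\beta$-ensemble. Equation (1.2) reads $m=-N/(z+T_nm)$, so the profile is $\mathrm i\pi$. By [VV], the marginal of the limit is Sine$_\beta$.

If $G_{-T_n}(T_n\,\cdot)\to\mathrm i\pi$, then by Hurwitz's theorem the equation $m=G_{-T_n}(T_n(m+z/T_n))$ has a solution tending to $\mathrm i\pi$. By uniqueness, this solution is $m^n_0(z)$.

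**Theorem 3(b) and (c).** Put

$$\Phi_n(w)=T_nG_{-T_n}(T_nw)-T_nw=\sum_i\frac1{a_i-w}-T_nv-T_nw.$$

By (2.1), for $w\in\mathbb H$,

$$m^n_t\big(-tw-(1+t/T_n)\Phi_n(w)\big)=w+\Phi_n(w)/T_n \tag{7.1}$$

whenever the argument on the left lies in $\mathbb H$. Under (1.3), locally uniformly,

$$\Phi_n(w)=p_3w^2+p_4w^3+O\big(p_4/\min|a_i|\big).$$

So $\Phi_n\to\Phi$, with $\Phi=-w^2$ in (b) and $\Phi=w^3$ in (c). By (7.1) and Montel's theorem, $m_0^n$ converges to the solution $m^*\in\mathbb H$ of $\Phi(m^*)=-z$. This is the stated profile. We have $t_*=\infty$, and $m_t^*$ solves $z=-tm-\Phi(m)$.

Next we check the labels. For $t\in[-T_n,-1]$, the argument in (7.1) is $|t|w+O(w^2)$ and is real for small real $w$. Hence $m^n_t$ extends holomorphically near $0$ and is real on the real axis there. By (2.3), $F^n_{-1}(0)=F^n_{-T_n}(0)=0$.

The limit of $\nu^n_{-1}$ has no atoms, since $m^*_{-1}$ is bounded on bounded sets. So $F^n_{-1}$ converges to a limit determined by $\Phi$, and by Lemma 7 so does $F^n_0$. Theorem 2(b) now gives convergence of the labelled curves to a limit that depends only on $\beta$ and $\Phi$.

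To identify the limit in (b), take $N$ points $a_i=-N^{1/3}$ on the line. If $X$ solves (1.1) from $0$ with $v=0$, then $\lambda(s)=e^{-s/2}X(e^s)$ is the stationary process of Section 1.2. By Brownian scaling, $(x_{1-k}(t))_{k,t}$ has the law of

$$N^{1/6}(1+tN^{-1/3})^{1/2}\,\lambda_k\big(\log(1+tN^{-1/3})\big)-2N^{2/3}-tN^{1/3}.$$

This converges to $\mathcal A_k^\beta(t)-t^2/4$.

The hypotheses of (c) are met by $N/2$ points at each of $\pm N^{1/4}$. For $\beta=1,2$ this is the Gaussian reference model of [CEKS]. For $\beta=2$ its limit is the Pearcey process [TW], with parameter $\alpha=-t$ in the notation of [CEKS].

It remains to show that the limiting curves in (c) are finite. Fix a compact time interval $I\ni0$. We have $|m_t^*(\mathrm iR)|\le C_IR^{1/3}$ for $t\in I$ and $R\ge2$. Also, $g_0(z_0)$ is bounded in $L^2$, by Lemma 9 and (2.5). Lemmas 5 and 6 give

$$\limsup_n\mathbb E\sup_{t\in I}\Big|\int(H_t-F_0)\rho_{\pm2R,R}\Big|\le C_IR^{2/3}.$$

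The limiting density at time $0$ is $\frac{\sqrt3}{2\pi}|s|^{1/3}$, so $\lim_n\int F_0\rho_{\pm2R,R}$ is of order $\pm R^{4/3}$. Hence, for each $i$,

$$\lim_{R\to\infty}\limsup_n\mathbb P\big(\sup\nolimits_I|x^n_i|>3R\big)=0.$$

**Theorem 3(d).** Put $w_n(z)=m^n_0(z)+z/T_n$. Then $w_n\to m^*$, and $\Phi_n(w_n(z))=-z$ by (1.2). Choose $z_0$ with $(m^*)'(z_0)\ne0$. Near $m^*(z_0)$, the functions $\Phi_n$ converge to minus the local inverse of $m^*$.

By (6.3) at $t=-T_n$, the measures $\sum_i(1+a_i^4)^{-1}\delta_{a_i}$ have bounded mass. Along a subsequence they converge weakly on $\mathbb R\cup\{\infty\}$, with some mass $\gamma$ at $\infty$. Then $\Phi_n'''=6\sum(a_i-w)^{-4}$ converges to the stated expression off the points $a_j^*$. Integrating, $\Phi_n$ converges there to a real meromorphic function $\Phi$. Since $m^*$ determines $\Phi$, no subsequence was needed.

If $\min|a_i|\to\infty$, then $\Phi$ is a real polynomial of degree at most $3$, with cubic coefficient $\gamma\ge0$. If $m^*$ is not affine, the degree is $2$ or $3$. A drift translates $w$, and translations of time and space change the linear and constant terms. With scaling and reflection, these reduce $\Phi$ to $-w^2$ or $w^3$. ∎

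**Theorem 4.** For $\alpha>0$, the process $\alpha\,\theta_{N+i}(\tau+Nt/\alpha^2)$ is a Dyson system with $\ell=2\pi\alpha$ and $v=0$. It starts at time $-T$, where $T=\alpha^2\tau/N$.

(a) Take $\alpha=N\varrho_\tau(E)$, subtract $\alpha E$, and add $vt$. Then $T\to\infty$ and

$$m_0(z)=\frac{\mathsf m(E+z/\alpha)}{\varrho_\tau(E)}-v,\qquad\mathsf m(z)=\frac12\int_{-\pi}^\pi\cot\frac{r-z}2\,\varrho_\tau(r)\,dr.$$

The function $\mathsf m$ is continuous up to the real axis [B2; AL, Appendix A], and $\operatorname{Im}\mathsf m(E)=\pi\varrho_\tau(E)$. With $v=\operatorname{Re}\mathsf m(E)/\varrho_\tau(E)$, the profile is $\mathrm i\pi$.

(b) and (c). Let $\tau\le4$, and put

$$\xi=2\arcsin(\sqrt\tau/2),\qquad b=\cot(\xi/2)=\sqrt{(4-\tau)/\tau}.$$

Subtract $\alpha\xi$ from the system. The $a_i$ are then the points $(2\pi k-\xi)N/(\alpha\tau)$, $k\in\mathbb Z$, each with multiplicity $N$, and $a_0<0<a_1$. Differentiating $\sum_k(2\pi k-\xi)^{-1}=-\frac12\cot(\xi/2)$ gives

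$$p_1=-\frac{\alpha\tau b}2,\qquad p_2=T,\qquad p_3=-\frac{\alpha^3\tau^2b}{2N^2}.$$

Add $v(t+T)$ with $v=p_1/T$. Since $\xi+\tau b/2=\Theta_\tau$, we get $x_i(0)=\alpha(\theta_{N+i}(\tau)-\Theta_\tau)$.

In (b), take $\alpha^3=2N^2/(\tau^2b)$. Then

$$p_3=-1,\qquad\min|a_i|\asymp N^{1/3}(4-\tau)^{1/6}\to\infty,\qquad p_4\le C\big(\sqrt N(4-\tau)\big)^{-2/3}\to0.$$

Also $T\ge|p_3|\min|a_i|\to\infty$. So Theorem 3(b) applies.

In (c), take $\tau=4$ and $\alpha=\frac12(3N^3)^{1/4}$. Then $p_1=p_3=0$, $\min|a_i|\asymp N^{1/4}$ and $T=\sqrt{3N}$. Since $\sum_k(2\pi k-\pi)^{-4}=1/48$, we have $p_4=16\alpha^4/(3N^3)=1$. Finally $N/\alpha^2=4/\sqrt{3N}$, and Theorem 3(c) applies. ∎
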